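\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\veta}{\boldsymbol{\eta}}
\newcommand{\matK}{\mathbf{K}}
\newcommand{\matP}{\mathbf{P}}
\newcommand{\matI}{\mathbf{I}}
\newcommand{\matA}{\mathbf{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\sinc}{sinc}

\begin{document}

\title{The Curse of Dimensionality for Integration of\\ Infinitely Smooth Functions}
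\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quadrature rules converge very fast on smooth integrands, and it is natural to hope that enough smoothness makes deterministic integration feasible in high dimension. The standard test case is the class of functions on $[0,1]^d$ whose partial derivatives of all orders are bounded by one. Wo\'zniakowski conjectured in 2003 that integration is intractable on this class. In this paper, we prove the conjecture in its strongest form: the problem suffers from the curse of dimensionality. For every fixed error $\eps<1$ and all large $d$, every deterministic algorithm needs at least $1.105^d$ function values, whereas $O(1.55^d)$ values suffice. Our argument is inspired by quadrature features for Gaussian process regression, where a good quadrature rule is turned into a low rank approximation of a kernel matrix. We use this connection in the opposite direction, and the hard integrand turns out to be a posterior variance. We also determine the $d$-th root of the complexity up to absolute constants, simultaneously for all dimensions and all errors below $1/2$. Finally, we find the asymptotically exact base of the exponential on large cubes, prove the curse on every domain of volume one, and locate the growth rate of directional derivatives at which the curse begins.
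\end{abstract}

\section{Introduction}

Integrals over many variables appear throughout statistics, machine learning and scientific computing. In a fixed dimension, their cost is governed by the smoothness of the integrand. With $r$ bounded derivatives, the optimal error of an $n$-point rule in dimension $d$ is of order $n^{-r/d}$, and for analytic integrands a tensor product of Gauss-Legendre rules converges faster than any power of $n$.

However, such rates say little about large $d$, since it may take exponentially many nodes before the error starts to decrease. A basic question of information-based complexity is whether unlimited smoothness prevents this. Consider the class
\[
\F_d=\left\{f\in C^\infty([0,1]^d)\,:\,\|D^\alpha f\|_\infty\le 1\text{ for all }\alpha\in\N_0^d\right\},
\]
and let $n(\eps,d)$ be the least number of function values with which a deterministic algorithm can integrate every $f\in\F_d$ to within $\eps$. The problem suffers from the \emph{curse of dimensionality} if $n(\eps,d)$ grows exponentially in $d$ for some fixed $\eps>0$. Wo\'zniakowski~\cite{W03} conjectured that integration on $\F_d$ is intractable. The question is Open Problem~2 in the monograph of Novak and Wo\'zniakowski~\cite{NW08}; see also the survey~\cite{N16}.

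For finite smoothness the answer is known. Hinrichs, Novak, Ullrich and Wo\'zniakowski proved the curse when the derivatives are bounded only up to a fixed order~\cite{HNUW14a,HNUW14b}, and later showed that the complexity then grows faster than exponentially~\cite{HNUW17}. Their proofs construct a \emph{fooling function}, that is, a function which vanishes at the nodes and has a large integral. It is obtained by smoothing a function which is zero on a neighborhood of the nodes. This is impossible in $\F_d$, whose members are analytic.

For $\F_d$ itself, Wojtaszczyk~\cite{Woj03} proved that $n(\eps,d)\to\infty$ as $d\to\infty$ for every $\eps<1$. The harder problem of uniform approximation is known to suffer from the curse~\cite{NW09}, while for some smaller classes of smooth functions the curse is absent~\cite{V14,HNU14}. The work closest to ours is the technique based on Vyb\'iral's variant of the Schur product theorem~\cite{V20,HKNV21,KV23}. It gives exponential lower bounds in certain Hilbert spaces of analytic functions, but its direct application to $\F_d$ concerns only exponentially small errors (see Section~\ref{subsec:comparison}). To the best of our knowledge, no lower bound for general algorithms on $\F_d$ was known to be superpolynomial in $d$ at a fixed error.

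In this paper we settle the problem. We prove that for all $d\ge1$ and $0<\eps<1$,
\begin{equation}
(1-\eps)^2\cdot1.04^d\;\le\;n(\eps,d)\;\le\;2\eps^{-3}\cdot1.55^d,\label{eq:intro-curse}
\end{equation}
and that $n(\eps,d)\ge1.105^d$ for fixed $\eps$ and large $d$ (Section~\ref{sec:curse}). The lower bounds allow arbitrary weights, adaptive nodes and nonlinear algorithms.

The idea comes from the Gauss-Legendre features of Fink Shustin and Avron~\cite{FA21}. They write a kernel matrix as an integral of rank one matrices $\z\z^*$, and observe that a rule with $n$ nodes which integrates the smooth functions $|\z^*\vv|^2$ accurately produces an accurate approximation of rank $n$. Gauss-Legendre quadrature then supplies such a rule. (Related connections between features and quadrature appear in~\cite{AKMMVZ17,B17}.) We read their implication backwards: \emph{if the matrix has no good approximation of rank $n$, then no rule with $n$ nodes is accurate}. With band-limited features, the relevant integrands lie in $\F_d$, while the matrix has exponentially many significant eigenvalues. This reduction is developed in Section~\ref{sec:reduction}.

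The reduction is nearly lossless. In Section~\ref{sec:sharp} we match it, for all dimensions, accuracies and side lengths of the cube, by rules assembled from Gauss-Legendre nodes. For the unit cube the outcome is
\begin{equation}
n(\eps,d)^{1/d}\;\asymp\;1+\frac{u}{\ln(2+u)},\qquad u=\frac{\ln(1/\eps)}{d},\label{eq:intro-sharp}
\end{equation}
with absolute constants, for all $d\ge1$ and $0<\eps<1/2$.

Section~\ref{sec:examples} applies the method to other domains and classes. On a cube of side $\gamma\to\infty$, the base of the exponential is $(1+o(1))\gamma/(2\pi)$. The curse holds on every domain of volume one. If directional derivatives are bounded instead of partial ones, the curse begins when the bound on the $m$-th derivative grows like $m^{m/2}$.

\section{Preliminaries}

\subsection{Notation and Basic Definitions}

For $\alpha\in\N_0^d$ we write $|\alpha|=\sum_i\alpha_i$, and $D^\alpha$ is the corresponding partial derivative. For $\vv\in\R^d$ we write $\partial_{\vv}=\sum_iv_i\,\partial/\partial x_i$. We set $\sinc t=\sin(t)/t$. The notation $a\asymp b$ means that $a/b$ lies between two positive absolute constants. We often use the bounds $(a/b)^b\le\binom ab\le(ea/b)^b$ and $m!\ge2(m/e)^m$ for $m\ge 1$.

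The eigenvalues of a positive semidefinite (PSD) trace class operator $\matK$ are denoted by $\lambda_0(\matK)\ge\lambda_1(\matK)\ge\cdots$, padded with zeros in finite dimension. The sum of all but the $n$ largest is
\[
\tail_n(\matK)=\sum_{j\ge n}\lambda_j(\matK).
\]
We rely on two classical inequalities. \emph{Ky Fan's inequality} states that $\Tr(\matP\matK)\le\sum_{j<n}\lambda_j(\matK)$ for every orthogonal projection $\matP$ of rank at most $n$. \emph{Bernstein's inequality}~\cite[Chapter 11]{Boas54} states that if $g$ is the Fourier transform of a finite complex measure supported in $[-\gamma,\gamma]$, then $\sup_\R|g'|\le\gamma\sup_\R|g|$.

\subsection{Worst-Case Integration}\label{subsec:worst}

An \emph{algorithm with $n$ nodes} evaluates a real function $f$ at no more than $n$ points, each of which may depend on the previous values, and returns an arbitrary function of what it has seen. All algorithms in this paper are deterministic. Given a probability measure $\mu$, the \emph{error} of an algorithm on a class of functions is the supremum, over the class, of the distance between its output and $\int f\,d\mu$. Unless stated otherwise, $\mu$ is uniform on $[0,1]^d$.

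For $\gamma>0$ let
\[
\F_d^\gamma=\left\{f\in C^\infty([0,1]^d)\,:\,\|D^\alpha f\|_\infty\le\gamma^{|\alpha|}\text{ for all }\alpha\in\N_0^d\right\}.
\]
These classes increase with $\gamma$. After rescaling, integration on $\F_d^\gamma$ is the problem of averaging, over a cube of side $\gamma$, a function whose partial derivatives are all bounded by one. Let $\err_\gamma(n,d)$ be the infimum of the errors on $\F_d^\gamma$ of algorithms with $n$ nodes, and let
\[
n_\gamma(\eps,d)=\min\{n:\err_\gamma(n,d)\le\eps\}.
\]
Thus $n(\eps,d)=n_1(\eps,d)$. Returning zero has error one, so only $\eps<1$ is of interest.

Lower bounds are obtained in the usual way. Let $\x_1,\dots,\x_n$ be the nodes which an algorithm uses on the zero function. If $f$ vanishes at these nodes, then the algorithm returns the same number on $f$ and on $-f$. If both functions belong to the class, its error is at least $|\int f\,d\mu|$.

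\subsection{Gauss-Legendre Quadrature}

The $m$-point Gauss-Legendre rule $G_m$ on $[0,1]$ has positive weights that sum to one, and is exact for polynomials of degree less than $2m$. By the classical remainder formula~\cite[Section 2.7]{DR84}, its error on $\F_1^\gamma$ is at most
\[
r_m=\frac{(m!)^4\,\gamma^{2m}}{(2m+1)\,((2m)!)^3}.
\]
For $m\ge1$ we have
\begin{equation}
r_1=\frac{\gamma^2}{24},\qquad\frac{r_{m+1}}{r_m}=\frac{\gamma^2(m+1)}{8(2m+3)(2m+1)^2}\le\frac{\gamma^2}{180},\qquad r_m\le\left(\frac{e\gamma}{4m}\right)^{2m},\label{eq:GL}
\end{equation}
where the last bound uses $\binom{2m}m\ge2^m$.

If exactness is required only up to a given total degree, most nodes of a tensor rule can be discarded. This is a form of Tchakaloff's theorem~\cite{T57}.

\begin{lem}\label{lem:compressed}
For every $m\ge1$ there is a rule on $[0,1]^d$ with at most $\binom{d+m-1}d$ nodes whose error on any $f\in C^m([0,1]^d)$ is at most
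\[
\left(\frac em\right)^m\sup\left\{|\partial_{\vv}^mf(\x)|\,:\,\x\in[0,1]^d,\ \vv\in[-\tfrac12,\tfrac12]^d\right\}.
\]
\end{lem}

\begin{proof}
The rule $G_m^{\otimes d}$ is exact on the polynomials of total degree less than $m$, which form a space of dimension $\binom{d+m-1}d$. By Carath\'eodory's theorem for cones, at most this many of its nodes carry a rule with nonnegative weights that is exact on the same space. The weights sum to one, so the error is at most twice the uniform distance between $f$ and its Taylor polynomial of degree $m-1$ at the center of the cube. The claim follows from the Lagrange form of the remainder and $2/m!\le(e/m)^m$.
\end{proof}

\section{From Integral Approximation to Matrix Approximation}\label{sec:reduction}

Let $\nu$ be a symmetric probability measure on $\R^d$. It is the spectral measure of the shift-invariant kernel
\[
\kappa(\x-\y)=\int e^{i\veta^T(\x-\y)}\,d\nu(\veta).
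\]
The feature vector $\z(\x)\in L^2(\nu)$ of a point $\x$ is the function $\veta\mapsto e^{i\veta^T\x}$. It has norm one, and $\z(\y)^*\z(\x)=\kappa(\x-\y)$. For a probability measure $\mu$ on $\R^d$, define
\begin{equation}
\matK=\int\z(\x)\z(\x)^*\,d\mu(\x).\label{eq:K}
\end{equation}
This operator is PSD and satisfies
\begin{equation}
\Tr\matK=1,\qquad\Tr\matK^2=\iint\kappa(\x-\y)^2\,d\mu(\x)\,d\mu(\y).\label{eq:traces}
\end{equation}
If $\mu$ is uniform on the cube and $\nu$ is a product of $d$ equal measures, then $\matK=\matK_1^{\otimes d}$, where $\matK_1$ is the corresponding operator in one dimension.

Eq.~\eqref{eq:K} is the representation used in~\cite{FA21}, with the roles of data and frequency exchanged. Applying a quadrature rule to it gives $\tilde\matK=\sum_{j=1}^nw_j\z(\x_j)\z(\x_j)^*$, which has rank at most $n$ whatever the signs and sizes of the weights. Suppose that the rule has error at most $\eps$ on all functions $\z(\x)^*\matA\z(\x)$ with $\matA$ Hermitian of operator norm at most one. Then $\tilde\matK$ is within $\eps$ of $\matK$ in trace norm, and so $\tail_n(\matK)\le\eps$. The next proposition shows that accuracy on smooth functions is enough to reach this conclusion.

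\begin{prop}\label{prop:reduction}
Suppose that $\nu$ is supported in $[-\gamma/2,\gamma/2]^d$. Consider integration with respect to $\mu$ on the class of all $f\in C^\infty(\R^d)$ with $\sup_{\R^d}|D^\alpha f|\le\gamma^{|\alpha|}$ for every $\alpha$. Then every algorithm with $n$ nodes has error at least $\tail_n(\matK)$. In particular, if $\mu$ is uniform on $[0,1]^d$, then
\[
\err_\gamma(n,d)\ge\tail_n(\matK).
\]
\end{prop}

The fooling function is supplied by the following lemma, which places no restriction on the support of $\nu$. It is the posterior variance of the Gaussian process with covariance $\kappa$ after noiseless observations at the nodes. The bound on its integral goes back to Micchelli and Wahba~\cite{MW81}.

\begin{lem}\label{lem:variance}
Given $\x_1,\dots,\x_n\in\R^d$, let $\matP$ be the orthogonal projection onto the span of $\z(\x_1),\dots,\z(\x_n)$, and let
\[
f(\x)=\z(\x)^*(\matI-\matP)\z(\x).
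\]
Then $0\le f\le1$ on $\R^d$, $f(\x_j)=0$ for every $j$, and $\int f\,d\mu\ge\tail_n(\matK)$.
\end{lem}

\begin{proof}
The value $f(\x)$ is the squared distance of the unit vector $\z(\x)$ from the range of $\matP$. This gives the first two claims. Moreover, $\int f\,d\mu=\Tr\matK-\Tr(\matP\matK)$, and the third claim follows from Ky Fan's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Take the function $f$ of Lemma~\ref{lem:variance} for the nodes used on the zero function. By Section~\ref{subsec:worst}, it suffices to bound its derivatives. Let $u_1,\dots,u_s$ be an orthonormal basis of the range of $\matP$. Then
\[
f(\x)=1-\sum_{l=1}^s\left|\int e^{i\veta^T\x}\,\overline{u_l(\veta)}\,d\nu(\veta)\right|^2.
\]
Expanding the squares shows that $f$ is the Fourier transform of a finite complex measure supported in $[-\gamma,\gamma]^d$. The same is therefore true of every $D^\alpha f$. The restriction of $D^\alpha f$ to a line parallel to a coordinate axis is the Fourier transform of a finite measure on $[-\gamma,\gamma]$, so Bernstein's inequality gives
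\[
\sup_{\R^d}\left|\frac{\partial}{\partial x_i}D^\alpha f\right|\le\gamma\sup_{\R^d}|D^\alpha f|,\qquad i=1,\dots,d.
\]
Since $|f|\le1$ on all of $\R^d$, induction on $|\alpha|$ yields $|D^\alpha f|\le\gamma^{|\alpha|}$.
\end{proof}

To turn a bound on the tail into a bound on $n$, note that $\tail_n(\matK)\le\eps<1$ and H\"older's inequality imply $1-\eps\le\sum_{j<n}\lambda_j(\matK)\le n^{1-1/r}(\Tr\matK^r)^{1/r}$ for every $r>1$. In that case,
\begin{equation}
n\ge(1-\eps)^{r/(r-1)}\,(\Tr\matK^r)^{-1/(r-1)}\qquad\text{and}\qquad n\ge\frac{1-\eps}{\lambda_0(\matK)}.\label{eq:holder}
\end{equation}

\section{The Curse of Dimensionality}\label{sec:curse}

In this section we prove Eq.~\eqref{eq:intro-curse}. The lower bound needs only two frequencies per coordinate. The upper bound uses a sparse combination of Gauss-Legendre rules.

\subsection{Feature Map}\label{subsec:cosine}

Let $0<\gamma\le4$, and let $\nu$ be uniform on $\{-\gamma/2,\gamma/2\}^d$, so that $\kappa(\x)=\prod_i\cos(\gamma x_i/2)$. We call this the \emph{cosine kernel}. In an orthonormal basis, the one dimensional feature vector is $(e^{i\gamma x/2},e^{-i\gamma x/2})^T/\sqrt2$. Hence
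\[
\matK_1=\frac12\begin{bmatrix}1&a\\ \bar a&1\end{bmatrix},\qquad a=\int_0^1e^{i\gamma x}\,dx,\qquad|a|=\sinc(\gamma/2).
\]
The eigenvalues of $\matK_1$ are $1-p$ and $p$, where
\begin{equation}
p=p(\gamma)=\frac{1-\sinc(\gamma/2)}2,\qquad\frac{\gamma^2}{60}\le p\le\frac{\gamma^2}{48}.\label{eq:p}
\end{equation}
The bounds follow from $t^2/6-t^4/120\le1-\sinc t\le t^2/6$. Thus $\matK$ has the eigenvalues $p^j(1-p)^{d-j}$ with multiplicities $\binom dj$, for $j=0,\dots,d$. Let $H(p)=-p\ln p-(1-p)\ln(1-p)$.

\begin{thm}\label{thm:curse}
Let $0<\eps<1$. Then $n(\eps,d)\ge(1-\eps)^2\cdot1.04^d$ for all $d$, and $n(\eps,d)\ge1.105^d$ for all sufficiently large $d$. More generally, for $0<\gamma\le4$,
\begin{equation}
\liminf_{d\to\infty}\frac{\ln n_\gamma(\eps,d)}d\ge H(p(\gamma))>0.\label{eq:entropy}
\end{equation}
\end{thm}

\begin{proof}
By Proposition~\ref{prop:reduction} and Eq.~\eqref{eq:holder}, for every $r>1$,
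\[
n_\gamma(\eps,d)\ge(1-\eps)^{r/(r-1)}\left(p^r+(1-p)^r\right)^{-d/(r-1)}.
\]
Take logarithms, divide by $d$, and let first $d\to\infty$ and then $r\to1$. This gives Eq.~\eqref{eq:entropy}.

For $\gamma=1$ we have $p=\frac12-\sin\frac12=0.02057\ldots$ and $H(p)=0.1002\ldots>\ln1.105$. For the bound that holds for all $d$, take $r=2$ and use $p^2+(1-p)^2=\frac32-\cos1<0.96<1/1.04$.
\end{proof}

The eigenvalue count behind Eq.~\eqref{eq:entropy} is the same as in the converse to Schumacher's quantum coding theorem~\cite{S95}.

\begin{rem}
Derivative information does not remove the curse. Suppose that a query returns all partial derivatives of order at most $m$ at a node. Let $\matP$ project onto the span of all $D^\beta\z(\x_j)$ with $|\beta|\le m$. Then all the queried derivatives of $f$ vanish, and the lower bounds hold for $n\binom{d+m}m$ in place of $n$. The extra factor is $e^{o(d)}$ when $m=o(d)$. Theorem~\ref{thm:curse} also applies to recovering $f\in\F_d$ from function values with error $\eps$ in $L^1$, since the recovered function can be integrated.
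\end{rem}

\subsection{Sparse Gauss-Legendre Rules}

For the upper bound we use Smolyak's construction~\cite{Sm63}. Its efficiency on smooth high dimensional integrands, including the gain from the symmetry of the one-point rule, is well known; see for example~\cite{HNU14,ZS20}. We need the following explicit version.

\begin{lem}\label{lem:smolyak}
Let $Q_0,Q_1,\dots$ be rules on $[0,1]$ with positive weights that sum to one. Suppose that $Q_j$ has $m_j$ nodes and error at most $\eps_j$ on $\F_1^\gamma$, where $\sum_j\eps_j<\infty$. Set $b_0=1$ and $b_j=\eps_{j-1}+\eps_j$ for $j\ge1$. Then for every $k\ge1$ there is a rule with at most $\sum_{|\alpha|<k}\prod_{i=1}^dm_{\alpha_i}$ nodes whose error on $\F_d^\gamma$ is at most
\[
t^{-k}\Big(\sum_{j\ge0}b_jt^j\Big)^d\qquad\text{for every }t\ge1.
\]
\end{lem}

\begin{proof}
Let $\Delta_0=Q_0$, $\Delta_j=Q_j-Q_{j-1}$, and $\Delta_\alpha=\Delta_{\alpha_1}\otimes\dots\otimes\Delta_{\alpha_d}$. The rule is $\sum_{|\alpha|<k}\Delta_\alpha$. It is a linear combination of the tensor rules $Q_{\alpha_1}\otimes\dots\otimes Q_{\alpha_d}$ with $|\alpha|<k$, which gives the number of nodes.

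We have $|\Delta_jg|\le b_j$ for $g\in\F_1^\gamma$. Applying $\Delta_j$ in one variable commutes with differentiation in the others, so it maps $\F_d^\gamma$ into $b_j\F_{d-1}^\gamma$. Hence $|\Delta_\alpha f|\le\prod_ib_{\alpha_i}$ for $f\in\F_d^\gamma$, and the series $\sum_\alpha\Delta_\alpha f$ converges absolutely. Its partial sum over $\{0,\dots,J\}^d$ is $Q_J^{\otimes d}f$. Replacing one factor at a time by the integral shows that this partial sum is within $d\eps_J$ of $\int f$. So the series converges to $\int f$, and the error of the rule is at most
\[
\sum_{|\alpha|\ge k}\prod_ib_{\alpha_i}\le t^{-k}\sum_{\alpha}\prod_ib_{\alpha_i}t^{\alpha_i}.\qedhere
\]
\end{proof}

We refer to the choice $Q_j=G_{j+1}$ as the \emph{sparse Gauss-Legendre rule of level $k$}. Here $b_j=r_j+r_{j+1}$ for $j\ge1$. Since $\sum_j(j+1)y^j=(1-y)^{-2}$, the bound on the number of nodes is the coefficient of $y^{k-1}$ in $(1-y)^{-2d-1}$, which is
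\begin{equation}
\binom{2d+k-1}{k-1}\le y^{-(k-1)}(1-y)^{-2d-1}\qquad(0<y<1).\label{eq:count}
\end{equation}

\begin{thm}\label{thm:upper}
For all $d\ge1$ and $0<\eps<1$ we have $n(\eps,d)\le2\eps^{-3}\cdot1.55^d$.
\end{thm}

\begin{proof}
Use the sparse Gauss-Legendre rule of level $k=\lceil0.11d+\log_3(1/\eps)\rceil$. By Eq.~\eqref{eq:GL} with $\gamma=1$,
\[
\sum_{j\ge0}b_j3^j\le1+\frac{181}{180}\cdot\frac3{24}\cdot\frac1{1-3/180}<1.128<3^{0.11}.
\]
Lemma~\ref{lem:smolyak} with $t=3$ bounds the error by $3^{-k+0.11d}\le\eps$. Eq.~\eqref{eq:count} with $y=1/27$ bounds the number of nodes by
\[
\frac{27}{26}\,\eps^{-3}\left(3^{0.33}\cdot\frac{27^2}{26^2}\right)^d,
\]
and the number in parentheses is $1.5496\ldots$
\end{proof}

\subsection{Comparison to Other Methods}\label{subsec:comparison}

The fooling functions of~\cite{HNUW14a,HNUW14b,HNUW17} vanish on balls around the nodes, and their integrals are bounded by comparing volumes. In our argument dimension takes the place of volume. Each node removes at most one dimension from the feature space, no matter how close it is to other nodes, and this is compatible with analyticity. Sums of squares that vanish at the nodes are also the classical tool for bounding the size of rules with polynomial exactness~\cite{St60}. Our sum of squares has the additional property of being bounded by one everywhere. Ostrovskii~\cite{O24} uses the same property of the function $\|\matP\z(\cdot)\|^2$, in one variable, to construct filters that reproduce shift-invariant subspaces.

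The Schur product technique~\cite{V20,HKNV21,KV23} applies to Hilbert spaces whose reproducing kernel is a square, such as $\kappa^2$. In our notation, the unit ball of that space consists of functions $\z^*\matA\z$ with $\matA$ of Hilbert-Schmidt norm at most one, and the error of a rule is the Hilbert-Schmidt norm of $\matK-\tilde\matK$. For the cosine kernel this ball is contained in $\F_d^\gamma$. But all its members have integrals at most $(\Tr\matK^2)^{1/2}$, which is exponentially small. The decisive point in Proposition~\ref{prop:reduction} is that the derivatives are controlled by the \emph{operator} norm of $\matA$. This admits $\matA=\matI-\matP$, whose Hilbert-Schmidt norm is exponentially large.

Monte-Carlo integration has root mean square error at most $n^{-1/2}$ on $\F_d$. Theorem~\ref{thm:curse} therefore separates deterministic from randomized integration exponentially on this class.

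\section{Sharp Bounds for All Parameters}\label{sec:sharp}

We now let $d$, $\gamma$ and the accuracy vary together. It is convenient to measure the number of nodes by an integer $k\ge1$, through the dimension $\binom{d+k}d$ of the space of polynomials of degree at most $k$. The error is then governed by the single quantity
\begin{equation}
\theta=\frac{\gamma^2d^2}{k(k+d)}.\label{eq:theta}
\end{equation}
We first bound the error from above, then from below, and finally combine the bounds.

\subsection{Bounding the Error from Above}

\begin{prop}\label{prop:upper}
There is a rule with at most $\binom{d+2k-1}d$ nodes whose error on $\F_d^\gamma$ is at most $\theta^k$.
\end{prop}

\begin{proof}
We may assume that $\theta<1$, since otherwise it suffices to return zero.

\paragraph{The case of $k\ge d$:} Use Lemma~\ref{lem:compressed} with $m=2k$. For $f\in\F_d^\gamma$ and $\vv\in[-\frac12,\frac12]^d$ we have $|\partial_{\vv}^mf|\le(\gamma d/2)^m$. Since $\gamma^2d^2/k^2\le2\theta$, the error is at most
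\[
\left(\frac{e\gamma d}{4k}\right)^{2k}\le\left(\frac{e^2\theta}8\right)^k\le\theta^k.
\]

\paragraph{The case of $k<d$:} Use the sparse Gauss-Legendre rule of level $k$. From $\theta<1$ we get $\gamma^2<2k/d<2$. Let $q=\gamma^2/12$. Then $q\le k/(k+d)$, and Eq.~\eqref{eq:GL} gives $b_j\le2(\gamma^2/24)^j\le q^j$ for $j\ge1$. Lemma~\ref{lem:smolyak} with $t=k/(q(k+d))\ge1$ bounds the error by
\[
\left(\frac{q(k+d)}k\right)^k\left(1+\frac kd\right)^d\le\left(\frac{e\,\theta\,(k+d)^2}{12d^2}\right)^k\le\theta^k.
\]
With $l=k-1<d$, the number of nodes is at most
\[
\binom{2d+l}l=\binom{d+l}l\prod_{j=1}^l\left(1+\frac d{d+j}\right)\le\binom{d+l}l\prod_{j=1}^l\left(1+\frac d{l+j}\right)=\binom{d+2l}d.\qedhere
\]
\end{proof}

\subsection{Bounding the Error from Below}

The cosine kernel gives an operator of rank $2^d$, so it says nothing about larger rules. We supplement it with the \emph{sinc kernel} $\kappa(\x)=\prod_i\sinc(\gamma x_i/2)$, for which $\nu$ is uniform on $[-\gamma/2,\gamma/2]^d$.

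\begin{lem}\label{lem:sinc}
For the sinc kernel, the eigenvalues $\lambda_j=\lambda_j(\matK_1)$ satisfy $\lambda_0\le2\pi/\gamma$ and
\[
\lambda_j\ge e^{-10\min(\gamma,\gamma^2)}\left(\frac\gamma{100j}\right)^{2j}\qquad(j\ge0),
\]
where the last factor is one for $j=0$.
\end{lem}

Estimates of this kind are known~\cite{BJK21}. A short proof of the form stated here appears in Appendix~\ref{app:sinc}.

\begin{prop}\label{prop:lower}
Let $n\le\frac12\binom{d+k}d$, and set $c_1=e^{-21}/(4\cdot800^2)$ and $C_1=30000$.
\begin{enumerate}
\item If $\theta\le1$, then $\err_\gamma(n,d)\ge(c_1\theta)^k$.
\item If $\theta\ge C_1$, then $\err_\gamma(n,d)\ge1/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N=\binom{d+k}d$. In each case we bound $\tail_n(\matK)$ for a suitable kernel and apply Proposition~\ref{prop:reduction}.

\paragraph{The case of $\theta\le1$:} We use the sinc kernel. The eigenvalues of $\matK$ are the products $\lambda_\alpha=\prod_i\lambda_{\alpha_i}$, $\alpha\in\N_0^d$. Draw $\alpha$ uniformly from the $N$ indices with $|\alpha|\le k$. Equivalently, $(\alpha,k-|\alpha|)$ is a uniform composition of $k$ into $d+1$ nonnegative parts. Hence
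\[
\mathbb E[\alpha_i]=\frac k{d+1},\qquad\mathbb E[\alpha_i(\alpha_i-1)]=\frac{2k(k-1)}{(d+1)(d+2)},\qquad\mathbb E\Big[\sum_i\alpha_i^2\Big]\le\frac{2k(k+d)}d.
\]
By Markov's inequality, at least $3N/4$ of these indices satisfy $\sum_i\alpha_i^2\le8k(k+d)/d$. Fix such an index, and let $s=|\alpha|$. If $s\ge1$, the weighted inequality of arithmetic and geometric means, together with $(k/s)^s\le e^{k/e}$, gives
\[
\prod_i\alpha_i^{\alpha_i}\le\Big(\frac1s\sum_i\alpha_i^2\Big)^s\le\left(\frac{8(k+d)}d\right)^se^{k/2}.
\]
The resulting bound also holds for $s=0$, with $0^0=1$.

The assumption $\theta\le1$ implies $\gamma^2d\le2k$ if $k\le d$, and $\gamma d\le2k$ if $k\ge d$. So $d\min(\gamma,\gamma^2)\le2k$. It also implies that $\beta=\gamma d/(800(k+d))$ is at most one. Lemma~\ref{lem:sinc} now yields
\[
\lambda_\alpha\ge e^{-20k}\cdot\beta^{2s}e^{-k}\ge e^{-21k}\beta^{2k}.
\]
After any $n\le N/2$ eigenvalues are removed, at least $N/4$ of these remain. Since $N\ge((k+d)/k)^k$,
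\[
\tail_n(\matK)\ge\frac14\left(e^{-21}\beta^2\,\frac{k+d}k\right)^k=\frac14\left(\frac{e^{-21}\theta}{800^2}\right)^k\ge(c_1\theta)^k.
\]

\paragraph{The case of $\theta\ge C_1$ and $d\le100k$:} We again use the sinc kernel. Now $k\ge(k+d)/101$, so
\[
\gamma\ge\sqrt{\frac{C_1}{101}}\cdot\frac{k+d}d\ge2\pi e\cdot\frac{k+d}d.
\]
Since $N\le(e(k+d)/d)^d$, the $n$ largest eigenvalues of $\matK$ sum to at most $\frac12N(2\pi/\gamma)^d\le\frac12$.

\paragraph{The case of $\theta\ge C_1$ and $d>100k$:} Let $\gamma_1=\sqrt{480k/d}$. Since $\gamma^2\ge C_1k/d$, we have $\gamma_1\le\min(\gamma,4)$. Eq.~\eqref{eq:p} gives $p(\gamma_1)\ge8k/d$, so by continuity $p(\gamma')=8k/d$ for some $0<\gamma'\le\gamma_1$. We use the cosine kernel with parameter $\gamma'$. Its eigenvalues $p^j(1-p)^{d-j}$ decrease in $j$, and
\[
n\le\left(\frac{e(k+d)}k\right)^k\le\left(\frac d{2k}\right)^{2k}\le\binom d{2k}.
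\]
Thus the $n$ largest eigenvalues all have $j\le2k$. Their sum is at most $\Pr[B\le2k]$, where $B$ is binomial with mean $8k$. By Chebyshev's inequality, this probability is at most $8k/(6k)^2<\frac12$.
\end{proof}

\subsection{The Complexity of Integration}

The two propositions give bounds of the same form, which differ by a constant factor in $\theta$ and, essentially, a factor of two in the polynomial degree.

\begin{thm}\label{thm:sharp}
There is an absolute constant $c>0$ such that for all integers $d,k\ge1$ and all $\gamma>0$, with $\theta$ as in Eq.~\eqref{eq:theta},
\begin{align*}
\err_\gamma(n,d)&\ge\min\left\{\tfrac12,(c\theta)^k\right\}&&\text{if }n\le\tfrac12\tbinom{d+k}d,\\
\err_\gamma(n,d)&\le\theta^k&&\text{if }n\ge\tbinom{d+2k-1}d.
\end{align*}
\end{thm}

\begin{proof}
Take $c=c_1/C_1$. Propositions~\ref{prop:upper} and~\ref{prop:lower} cover everything except the lower bound for $1<\theta<C_1$. In that range, decrease $\gamma$ until the quantity in Eq.~\eqref{eq:theta} equals one. The class shrinks, so the error is at least $c_1^k\ge(c\theta)^k$.
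\end{proof}

Solving for the number of nodes gives the following statement, which contains Eq.~\eqref{eq:intro-sharp}.

\begin{cor}\label{cor:complexity}
Let $0<\eps<1/2$.
\begin{enumerate}
\item For all $d\ge1$ and $\gamma\ge1$,
\[
n_\gamma(\eps,d)^{1/d}\asymp\gamma\left(1+\frac u{\ln(2+u)}\right),\qquad u=\frac{\ln(1/\eps)}{\gamma d}.
\]
\item For $0<\gamma\le1$, the lower and upper limits of $d^{-1}\ln n_\gamma(\eps,d)$ as $d\to\infty$ are both $\asymp\gamma^2\ln(2/\gamma)$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $w=1+u/\ln(2+u)$. From $\ln(2+u)\le\sqrt{2+u}$ we get $2w\ge\sqrt{2+u}$. Also $w\le1+2u\le(2+u)^2$. These bounds imply
\[
w\ln(2w)\ge\frac u2,\qquad w\ln w=\ln w+\frac{u\ln w}{\ln(2+u)}\le4u.
\]
For the upper bound in the first claim, take $k=\lceil2\gamma dw\rceil$. Then $\theta\le(2w)^{-2}$, so $\theta^k\le e^{-4\gamma dw\ln(2w)}\le\eps$. The number of nodes is at most $(e(1+2k/d))^d\le(7e\gamma w)^d$.

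For the lower bound, let $A=\max\{9,\sqrt{2/c}\}$. We show that $n_\gamma(\eps,d)\ge(\gamma w/(2A))^d$. This is clear if $\gamma w\le A$, since at least one node is needed. Otherwise let $k=\lfloor\gamma dw/A\rfloor\ge d$. Then $c\theta\ge c\gamma^2d^2/(2k^2)\ge w^{-2}$, and
\[
(c\theta)^k\ge e^{-2\gamma dw\ln(w)/A}\ge e^{-8\gamma du/A}>\eps.
\]
By Theorem~\ref{thm:sharp}, $n_\gamma(\eps,d)>\frac12\binom{d+k}d\ge\frac12(1+k/d)^d\ge\frac12(\gamma w/A)^d$.

In the second claim, Eqs.~\eqref{eq:p} and~\eqref{eq:entropy} bound the lower limit from below by $(\gamma^2/60)\ln(48/\gamma^2)$. For the upper limit, take $k=\lceil2\gamma^2d\rceil$. Then $\theta\le1/2$, so $\theta^k\le\eps$ for large $d$. Since $\ln\binom{d+2k}d\le2k\ln(e(1+d/(2k)))$, the upper limit is at most $4\gamma^2\ln(e(1+1/(4\gamma^2)))$.
\end{proof}

\section{Examples of Other Domains and Function Classes}\label{sec:examples}

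In Section~\ref{sec:reduction} we were free to choose both $\mu$ and $\nu$. We now give three further applications.

\subsection{Large Cubes}

For large $\gamma$, the bound obtained from the sinc kernel has the correct leading constant. It can be viewed as a counterpart, for integration, of Landau's density condition for sampling band-limited functions~\cite{L67}.

\begin{thm}\label{thm:nyquist}
Let $0<\eps<1$. For all $d$ and $\gamma$ we have $n_\gamma(\eps,d)\ge(1-\eps)(\gamma/(2\pi))^d$. For $\gamma\ge256$,
\[
\limsup_{d\to\infty}n_\gamma(\eps,d)^{1/d}\le\frac\gamma{2\pi}+O(\sqrt\gamma\,\ln\gamma),
\]
with an absolute implied constant.
\end{thm}

\begin{proof}
The lower bound follows from Proposition~\ref{prop:reduction}, Eq.~\eqref{eq:holder} and Lemma~\ref{lem:sinc}.

For the upper bound, let $\delta=2/\sqrt\gamma\le1/8$. Let $Q_0$ be the composite midpoint rule with $m=\lceil\gamma/(2\pi)+\sqrt\gamma\rceil$ nodes, and let $\rho=\gamma/(2\pi m)<1$. We estimate the error of $Q_0$ by the Euler-Maclaurin expansion. Define
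\[
B_s(x)=\sum_{l\ne0}\frac{(-1)^le^{2\pi ilmx}}{(2\pi ilm)^s}.
\]
The function $B_1$ vanishes at $0$ and $1$, has slope $-1$, and jumps by $1/m$ at each node. Hence $Q_0g-\int_0^1g=-\int_0^1g'B_1$. For $s\ge2$ we have $B_s'=B_{s-1}$ almost everywhere and $|B_s|\le4(2\pi m)^{-s}$. Let $g\in\F_1^\gamma$ and integrate by parts repeatedly. The remainder $\int g^{(s)}B_s$ is at most $4\rho^s$ in absolute value and tends to zero, so the boundary terms give
\[
\Big|Q_0g-\int_0^1g\Big|\le\sum_{s\ge2}\frac{8\gamma^{s-1}}{(2\pi m)^s}\le\frac8\gamma\cdot\frac\rho{1-\rho}\le\frac8\gamma\cdot\frac{\sqrt\gamma}{2\pi}\le\delta.
\]

For $j\ge1$ let $Q_j=G_{j\lceil\gamma\rceil}$. This rule has at most $7^jm$ nodes, and by Eq.~\eqref{eq:GL} its error is at most $2^{-j\gamma}\le\delta^{2j}\le\delta^{j+1}$. So Lemma~\ref{lem:smolyak} applies with $b_j\le(2\delta)^j$. With $t=2$, the error is at most $2^{-k}(1-4\delta)^{-d}\le2^{-k+8\delta d}$, which is at most $\eps$ for $k=\lceil8\delta d+\log_2(1/\eps)\rceil$. The number of nodes is at most $m^d7^k\binom{d+k}k$. Therefore
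\[
\limsup_{d\to\infty}n_\gamma(\eps,d)^{1/d}\le m\left(7e\Big(1+\frac1{8\delta}\Big)\right)^{8\delta}=\frac\gamma{2\pi}+O(\sqrt\gamma\,\ln\gamma).\qedhere
\]
\end{proof}

\subsection{Arbitrary Domains of Volume One}

The curse does not depend on the product structure of the cube.

\begin{thm}\label{thm:domains}
Let $\Omega\subset\R^d$ be a measurable set of volume one, and let $0<\eps<1$. Suppose that an algorithm with $n$ nodes in $\R^d$ computes $\int_\Omega f$ to within $\eps$ for every $f\in C^\infty(\R^d)$ with $\sup_{\R^d}|D^\alpha f|\le1$ for all $\alpha$. Then $n\ge(1-\eps)^2e^{d/215}$.
\end{thm}

\begin{proof}
Let $\mu$ be uniform on $\Omega$, and use the sinc kernel with $\gamma=1$. Ball's integral inequality~\cite{Ball86} states that $\int_\R|\sinc t|^{2q}\,dt\le\pi/\sqrt q$ for $q\ge1$. Together with Jensen's inequality it gives, for every $\x$,
\[
\int_\Omega\kappa(\x-\y)^2\,d\y\le\left(\int_{\R^d}|\kappa(\y)|^{2q}\,d\y\right)^{1/q}\le\left(\frac{2\pi}{\sqrt q}\right)^{d/q}.
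\]
Take $q=4\pi^2e$. By Eq.~\eqref{eq:traces}, $\Tr\matK^2\le e^{-d/(8\pi^2e)}\le e^{-d/215}$. The claim follows from Proposition~\ref{prop:reduction} and Eq.~\eqref{eq:holder} with $r=2$.
\end{proof}

\subsection{Directional Derivatives}

Given positive numbers $M_1,M_2,\dots$ that do not depend on $d$, consider the class
\[
\mathcal G_d=\left\{f\in C^\infty([0,1]^d)\,:\,\|f\|_\infty\le1,\ \|\partial_{\vv}^mf\|_\infty\le M_m\text{ for all }m\ge1,\ \|\vv\|_2=1\right\}.
\]
For $M_m=1$ there is no curse~\cite{HNU14}. The infinitely smooth fooling functions of~\cite{HNUW14b} are not analytic, so they require bounds that grow faster than $m!$ (although these bounds may decrease with $d$). The Gaussian kernel shows that the transition takes place at $m^{m/2}$.

\begin{thm}\label{thm:directional}
Fix $0<\eps<1$, and let $n_d$ be the least number of nodes needed for error $\eps$ on $\mathcal G_d$.
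\begin{enumerate}
\item If $\inf_mM_m^{1/m}/\sqrt m>0$, then $n_d\ge(1-\eps)^2b^d$ for some $b>1$ that does not depend on $d$ or $\eps$.
\item If $M_m^{1/m}/\sqrt m\to0$, then $\ln n_d=o(d)$.
\end{enumerate}
\end{thm}

\begin{proof}
For the first claim, let $\sigma=\frac12\inf_mM_m^{1/m}/\sqrt m$ and $\nu=\mathcal N(0,\sigma^2\matI_d)$, so that $\kappa(\x)=e^{-\sigma^2\|\x\|_2^2/2}$. All moments of $\nu$ are finite, so $\z$ is a smooth map into $L^2(\nu)$. For a unit vector $\vv$ and $0\le j\le m$,
\[
\|\partial_{\vv}^j\z(\x)\|^2=\int(\veta^T\vv)^{2j}\,d\nu(\veta)=\sigma^{2j}(2j-1)!!\le(\sigma^2m)^j,
\]
since $(2j-1)!!\le j^j$. By the Leibniz rule, the function of Lemma~\ref{lem:variance} satisfies
\[
|\partial_{\vv}^mf(\x)|\le\sum_{j=0}^m\binom mj\|\partial_{\vv}^j\z(\x)\|\,\|\partial_{\vv}^{m-j}\z(\x)\|\le(2\sigma\sqrt m)^m\le M_m.
\]
Thus $\pm f\in\mathcal G_d$, and error $\eps$ requires $\tail_n(\matK)\le\eps$. By Eq.~\eqref{eq:traces}, $\Tr\matK^2=b^{-d}$ with $b^{-1}=\int_0^1\int_0^1e^{-\sigma^2(x-y)^2}\,dx\,dy<1$. Now apply Eq.~\eqref{eq:holder} with $r=2$.

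The second claim follows from the Taylor argument of~\cite{HNUW14b,V14}. Fix $\delta>0$ and use Lemma~\ref{lem:compressed} with $m=\lceil\delta d\rceil$. The vectors $\vv$ in that lemma have length at most $\sqrt d/2$, so the error is at most
\[
\left(\frac e{2\sqrt\delta}\cdot\frac{M_m^{1/m}}{\sqrt m}\right)^m,
\]
which tends to zero as $d\to\infty$. Hence $\limsup_dd^{-1}\ln n_d\le\delta\ln(e(1+1/\delta))$, and we let $\delta\to0$.
\end{proof}

\section{Conclusions and Future Work}

We proved that deterministic integration of functions whose partial derivatives are all bounded by one requires exponentially many function values, and that exponentially many suffice. The correspondence between quadrature rules and low rank approximations, which is used in~\cite{FA21} to construct features, also gives lower bounds for quadrature. For band-limited features, these bounds are matched by rules built from Gauss-Legendre nodes, up to the constants in Theorem~\ref{thm:sharp}.

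Several questions remain open:
\begin{itemize}
\item We did not determine the exact base of the exponential on the unit cube. For fixed $\eps$, the limit points of $n(\eps,d)^{1/d}$ lie between $1.105$ and $1.55$. We do not know whether the limit exists, or whether it depends on $\eps$.
\item The two bounds in Theorem~\ref{thm:sharp} differ by a factor of two in the degree. The same factor separates the classical lower and upper bounds on the size of polynomially exact rules~\cite{St60,T57}. We also made no attempt to optimize the constant $c$.
\item Proposition~\ref{prop:reduction} holds for every measure $\mu$, but our upper bounds are for cubes. It would be interesting to know for which measures the eigenvalues of band-limited kernels determine the complexity of integration.
\end{itemize}

\appendix

\section{Analysis of the Eigenvalues of the Sinc Kernel}\label{app:sinc}

\begin{proof}[Proof of Lemma~\ref{lem:sinc}]
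Translating the interval of integration conjugates $\matK_1$ by a unitary operator, so we may replace $[0,1]$ with $[-\frac12,\frac12]$. For $g\in L^2(\nu)$,
\[
g^*\matK_1g=\int_{-1/2}^{1/2}|h(x)|^2\,dx,\qquad h(x)=\frac1\gamma\int_{-\gamma/2}^{\gamma/2}g(\eta)e^{-i\eta x}\,d\eta.
\]
By Plancherel's theorem, $\int_\R|h|^2=(2\pi/\gamma)\|g\|^2$. This proves $\lambda_0\le2\pi/\gamma$.

Next we show that
\begin{equation}
\lambda_j\ge\left(\frac\gamma{100j}\right)^{2j}\qquad\text{if }j\ge1\text{ and }\gamma\le\pi(j+1).\label{eq:large-j}
\end{equation}
Let $m=j+1$, and divide $[-\gamma/2,\gamma/2]$ into $m$ equal intervals. Consider the $m$-dimensional space of functions $g$ that take constant values $g_0,\dots,g_j$ on these intervals. With $q(\zeta)=\sum_{l=0}^jg_l\zeta^l$, we have
\[
|h(x)|=\frac1m\left|\sinc\Big(\frac{\gamma x}{2m}\Big)\right|\,|q(e^{-i\gamma x/m})|,\qquad\|g\|^2=\frac1m\sum_l|g_l|^2\le\frac1m\max_{|\zeta|=1}|q(\zeta)|^2.
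\]
For $|x|\le\frac12$ the argument of the sinc is at most $\pi/4$ in absolute value, so the square of the sinc is at least $\frac12$.

Fix $s\in[-\frac12,-\frac12+\frac1m]$, and let $\zeta_l=e^{-i\gamma(s+l/m)/m}$ for $l=0,\dots,j$. The angle between $\zeta_l$ and $\zeta_{l'}$ is $\gamma|l-l'|/m^2\le\pi$, so $|\zeta_l-\zeta_{l'}|\ge2\gamma|l-l'|/(\pi m^2)$. On the unit circle, the Lagrange polynomials $L_0,\dots,L_j$ of these points therefore satisfy
\[
\sum_{l=0}^j|L_l(\zeta)|\le\left(\frac{\pi m^2}\gamma\right)^j\sum_{l=0}^j\frac1{l!\,(j-l)!}=\frac1{j!}\left(\frac{2\pi m^2}\gamma\right)^j\le\left(\frac{4\pi ej}\gamma\right)^j=:\Lambda,
\]
where we used $m^j/j!\le e^j$ and $m\le2j$. Hence $\max_{|\zeta|=1}|q(\zeta)|^2\le\Lambda^2\sum_l|q(\zeta_l)|^2$. Averaging over $s$ gives
\[
\|g\|^2\le\Lambda^2\int_{-1/2}^{1/2}|q(e^{-i\gamma x/m})|^2\,dx\le2m^2\Lambda^2\,g^*\matK_1g.
\]
By the Courant-Fischer theorem, $\lambda_j\ge1/(2m^2\Lambda^2)$. Since $2m^2\le8^j$ and $4\pi e\sqrt8<100$, Eq.~\eqref{eq:large-j} follows.

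It remains to treat the indices not covered by Eq.~\eqref{eq:large-j}. If $\gamma\le\pi$, only $j=0$ is left. Taking $g=1$ gives
\[
\lambda_0\ge\sinc^2(\gamma/4)\ge(1-\gamma^2/96)^2\ge e^{-\gamma^2/24}\ge e^{-10\min(\gamma,\gamma^2)}.
\]
If $\gamma>\pi$, then Eq.~\eqref{eq:large-j} covers all $j\ge j_0=\lfloor\gamma\rfloor$. For $j<j_0$ we have $\lambda_j\ge\lambda_{j_0}\ge100^{-2\gamma}\ge e^{-9.3\gamma}$, while $(\gamma/(100j))^{2j}\le e^{2\gamma/(100e)}\le e^{0.1\gamma}$. Thus $\lambda_j\ge e^{-10\gamma}(\gamma/(100j))^{2j}$ for these indices as well.
\end{proof}

\end{document}
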